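\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,enumerate,fullpage}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\title{Decremental connectivity in general graphs\\ in $O(m(\log\log n)^7)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Monte Carlo algorithm that maintains connectivity in an arbitrary undirected graph under edge deletions.
It answers queries in constant time, and its expected total update time is $O(m(\log\log n)^7)$.
For sparse graphs the best earlier bound was $O(m\log n(\log\log n)^2)$.
This proves the conjecture of Łącki and Sankowski that $m$ deletions can be processed in $o(m\log n)$ time.
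\end{abstract}

\section{Introduction}

In the \emph{decremental connectivity} problem we are given an undirected graph with $n$ vertices and $m$ edges.
Its edges are deleted one at a time, and between the deletions we must decide whether given pairs of vertices are still connected.
In the \emph{fully dynamic} problem edges may also be inserted.

Łącki and Sankowski~\cite{LS} solved the decremental problem for planar graphs in linear total time with constant query time.
They conjectured that in general graphs, too, one can beat the logarithmic cost per operation that is unavoidable in the fully dynamic problem.
We prove this conjecture.
In fact, dropping planarity costs at most a factor polynomial in $\log\log n$.

\subsection{Prior work}

Fully dynamic connectivity can be solved deterministically in $O(\log^2 n)$ amortized time per update~\cite{HLT}, and even in $O(\log^2 n/\log\log n)$ time~\cite{WN}.
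The best randomized bound is $O(\log n(\log\log n)^2)$, due to Huang et al.~\cite{HHKPT}.
P\v{a}tra\c{s}cu and Demaine~\cite{PD} proved an $\Omega(\log n)$ lower bound that allows both amortization and randomization.

Faster decremental algorithms are known in two situations.
The first is when the graph has small separators.
Linear total time was achieved for trees~\cite{ASS}, for planar graphs~\cite{LS}, and by Holm and Rotenberg~\cite{HR} for graphs given with suitable $r$-divisions, which covers minor-free graphs.
The second is when the graph has many edges.
Thorup~\cite{Thorup} obtained $O(m\log(n^2/m)+n\log^3 n(\log\log n)^2)$ total time, and Aamand et al.~\cite{AKLPRT} gave a Monte Carlo algorithm with total time $O(m+n\log^7 n)$.

For general graphs with $m=O(n\log^6 n)$ none of these bounds is $o(m\log n)$.
For graphs of maximum degree three, we know of no earlier method that beats the fully dynamic algorithm.

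\subsection{Our results}

Our algorithm handles any sequence of deletions from any graph in $O(m(\log\log n)^7)$ expected time, including preprocessing.
A query takes constant time in the worst case, and with high probability all answers are correct (Theorem~\ref{thm:main}).
So the decremental problem is easier than the fully dynamic one at every density.
Amortization is necessary, since the worst-case complexity is $\Omega(\log n/\log\log n)$ already in trees~\cite{AHR}.
We do not obtain linear time, and we have not tried to optimize the exponent $7$.

The planar algorithm uses an $r$-division to pass to a graph with few vertices.
An expander has no such division, so we need a different reduction.
We choose $n/\log^{\Theta(1)}n$ random \emph{terminals} and give every vertex a \emph{height}, which is roughly its distance from the terminals.
Heights only increase, so the vertices of height at most $k$ induce a graph that only shrinks.
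Every component of this graph contains a terminal.
Hence passing from height $k-1$ to height $k$ is a connectivity problem with many edges and few vertices, and such a problem can be solved in constant time per edge.

An edge pays again whenever one of its endpoints changes its height or the terminal it is assigned to.
This is cheap where balls grow quickly, because heights are small there.
Where balls grow slowly we contract edges, so that only $O(n/2^i)$ edges ever reach height $2^i(\log\log n)^2$ uncontracted.
This takes $\Theta(\log\log n)$ stages, so we cannot afford to lose even a constant factor in each of them.
We therefore do not contract whole balls.
We slice every ball into thin bands of similar height, and contract only the components of the bands.

Several ingredients are borrowed.
Section~\ref{sec:links} adapts the algorithm of Aamand et al.~\cite{AKLPRT} to vertices that split.
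Alternating sampling with the removal of small cuts is their idea, and so is finding these cuts with the XOR technique of~\cite{AGM,KKM}.
Heights are maintained as in the algorithm of Even and Shiloach~\cite{ES}.
Repeated contraction of balls goes back to Alon et al.~\cite{AKPW}, and cutting along shifted distance levels to Baker~\cite{Baker}.
Growing a ball around a vertex that has moved too far from a source is a known tool in decremental algorithms~\cite{BPW,CZ}, as is breaking ties by a random permutation~\cite{BKS,FG}.
What is new, to our knowledge, is the layered reduction from sparse to dense instances and the contraction scheme that makes it efficient.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation.
Section~\ref{sec:links} solves the problem with few vertices.
Section~\ref{sec:heights} defines the heights and shows how to maintain them.
In Section~\ref{sec:main} we combine the two and obtain the main result.

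\section{Preliminaries}
\label{sec:prelim}

We work on the word RAM with words of $\Theta(\log n)$ bits, and $\log$ is the binary logarithm.
We ignore isolated vertices, so $m\ge n/2$.
Replace each vertex of degree $d$ by a path on $d$ vertices, one for each incident edge.
This preserves connectivity and gives a graph with $2m$ vertices and maximum degree at most $3$.
Until Theorem~\ref{thm:main}, $G=(V,E)$ is this graph and $n=|V|$.
We assume that $n$ is large and put $\lambda=\lceil\log\log n\rceil$.

The sequence of deletions is fixed in advance, but is revealed to the algorithm one edge at a time.
\emph{Round} $0$ is the preprocessing, and round $t$ handles the $t$-th deletion.

An event holds \emph{with high probability} (w.h.p.) if it has probability at least $1-n^{-\gamma}$, where $\gamma\ge1$ is a constant of our choice.
We call the complement of such an event a \emph{failure}.
Our bounds on expected time count only the runs without a failure.
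This is enough.
Such runs will take $n\log^{O(1)}n$ steps even in the worst case, so we may abandon a run after $n^2$ steps, and then failures add $O(n)$ to the expectation.

\begin{lemma}[\cite{HLT}]
\label{lem:hlt}
A spanning forest of a $k$-vertex graph, initially without edges, can be maintained under edge insertions and deletions deterministically in $O(\log^2k)$ amortized time per update.
\end{lemma}

The forest is stored in balanced search trees.
So when a deletion splits a component, we can compare the sizes or total vertex weights of the two pieces, and list either piece, in $O(\log k)$ time per listed vertex.

A partition of an $N$-element set is \emph{refining} if it changes only by splitting a part in two.
To \emph{maintain} it means to announce every split by listing the smaller of the two new parts.
Each element is listed at most $\log N$ times.
The receiver of the announcements can thus keep the identifiers, sizes and contents of the parts in $O(N\log N)$ total time.

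\section{$O(M+N\log^9 n)$ time algorithm for few terminals}
\label{sec:links}

Let $T$ be a set of $N$ terminals, and let $\A$ be a refining partition of $T$ that is maintained for us.
A \emph{link} has two \emph{ends}, and each end has a \emph{label} in $T$.
For a set $X$ of links, $\A+X$ denotes the partition obtained from $\A$ by merging, for each link, the parts that contain its two labels.
A link \emph{leaves} a set $C\subseteq T$ if exactly one of its ends has its label in $C$.

\begin{definition}
\label{def:batch}
Initially $\A=\{T\}$ and $X=\emptyset$.
A \emph{batch} consists of the following operations, in this order:
\begin{enumerate}[(1)]
\item insertions of links whose two labels lie in one part of $\A$, and \emph{relabelings}, each of which replaces the label of an end by a terminal from the same part of $\A$;
\item deletions of links;
\item splits of $\A$.
\end{enumerate}
\end{definition}

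Operations of type (1) do not change $\A+X$, so this partition is refining.
Let $M$ be the total number of insertions and relabelings.
We assume that $N$, $M$ and the number of batches are at most $n^2$.
We begin with an algorithm in which only relabelings are cheap.

\begin{lemma}
\label{lem:explicit}
If there are $I$ insertions, then $\A+X$ can be maintained deterministically in $O(M+(N+I)\log^3n)$ total time.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:hlt} to the multigraph with one vertex for each part of $\A$, weighted by its size, and one edge for each link.
Its components correspond to the parts of $\A+X$.
Every terminal keeps a list of the ends labeled with it.
A relabeling moves an end between two lists and leaves the multigraph unchanged.

Suppose that a part splits and $C$ is the smaller piece.
We create a vertex for $C$ and join it to the old vertex by a temporary edge.
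Then we \emph{reattach} every end with a label in $C$, inserting the new edge before deleting the old one.
Finally we delete the temporary edge.
Only this last step, or the deletion of a link, can split a component.
When that happens we list the terminals of the lighter piece.

The part containing the label of a given end only shrinks, and its size halves whenever the end is reattached.
So there are $O(N+I\log n)$ updates of the multigraph.
\end{proof}

\begin{lemma}
\label{lem:dense}
Suppose that the batches are independent of the random choices made below.
Then $\A+X$ can be maintained, correctly w.h.p., in $O(M+N\log^9n)$ expected total time.
\end{lemma}

\begin{proof}
Let $q=\lceil\log N\rceil$ and $P=\lceil\log^4n\rceil$.
On insertion, each link receives a uniformly random \emph{color} from $\{0,\dots,P-1\}$.

\medskip\noindent\emph{The levels.}
We define partitions $\A_0=\A,\A_1,\dots,\A_q$.
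Each \emph{level} $i=0,\dots,q-1$ occasionally \emph{cuts off} a set of terminals.
Let $\B_i$ be the partition in which two terminals lie in the same \emph{block} if no set cut off so far by a level below $i$ separates them.
A link is \emph{$i$-live} if its labels lie in one block of $\B_i$.
After each batch, the levels do the following in increasing order.
\begin{enumerate}[(a)]
\item Set $\A_{i+1}=\A_i+\{\text{$i$-live links of color $i$}\}$.
\item While some part $C$ of $\A_i$ is also a part of $\A_{i+1}$ and contains at most half of the terminals of its block of $\B_{i+1}$, cut off such a part. If there are several, take the one with the smallest terminal.
\end{enumerate}
By induction, $\A_i$ is refining, coarser than $\A$ and finer than $\B_i$.
Indeed, suppose this holds for $i$.
Insertions and relabelings take place inside parts of $\A_i$, and a link that is not $i$-live never becomes $i$-live again.
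So $\A_{i+1}$ is refining.
It is finer than $\B_i$, because (a) uses only $i$-live links.
It is finer than $\B_{i+1}$, because every set cut off by level $i$ was once one of its parts.

After (b), in each block of $\B_{i+1}$ all parts of $\A_i$ but at most one have been merged with another part.
Thus a block with $k$ parts of $\A_i$ has at most $1+(k-1)/2$ parts of $\A_{i+1}$, and
\[
|\A_{i+1}|-|\B_{i+1}|\le\tfrac12\bigl(|\A_i|-|\B_{i+1}|\bigr)\le\tfrac12\bigl(|\A_i|-|\B_i|\bigr).
\]
It follows that $\A_q=\B_q$.
Let $D$ be the set of links that are not $q$-live.
Every other link lies inside a part of $\A_q$, so $\A+X=\A_q+D$.

\medskip\noindent\emph{The cuts are small.}
Reveal, for each link, its color if it is less than $i$, and otherwise only the fact that it is at least $i$.
This determines $\A_i$ and $\B_i$ after every batch.
An $i$-live link of color $j<i$ is $j$-live, so it does not leave a part of $\A_i$.
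Hence the $i$-live links leaving a part of $\A_i$ have color $i$ independently, each with probability at least $1/P$.
Take $\delta=\Theta(P\log n)$ with a large enough constant.
By a union bound over levels, batches and parts, w.h.p.\ every part of $\A_i$ left by more than $\delta$ links that are $i$-live is left by one of color $i$.

So a set $C$ cut off by level $i$ is left by at most $\delta$ links that are $i$-live.
All other links leaving $C$ are already in $D$.
Each level cuts off fewer than $N$ sets, so at most $qN\delta=O(N\log^6n)$ links ever enter $D$.
Also, cutting off $C$ at least halves the block of $\B_{i+1}$ of each terminal in $C$, and relabelings stay inside blocks.
This gives:
\begin{quote}
$(*)$ each terminal, and the label of each end, belongs to at most $q^2$ of the sets cut off.
\end{quote}

\noindent\emph{Finding the cuts.}
Let $Q=\delta q^2=O(\log^7n)$.
Each link also receives a random \emph{class} from $\{1,\dots,Q\}$ and a random \emph{fingerprint} of $\Theta(\log n)$ bits.
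For each terminal and class, we store a list of the ends with this label and class whose links are not in $D$, together with the XOR of their fingerprints.
This costs $O(1)$ per operation on a link.

When $C$ is cut off, we compute for each class the XOR over all terminals of $C$.
Links with both labels in $C$ cancel.
The sets cut off depend only on the colors, so w.h.p.\ the result is nonzero exactly for the classes of the links that now enter $D$.
We find these links by scanning the lists of these at most $\delta$ classes in $C$.
By $(*)$, the XORs cost $O(Nq^2Q)=O(N\log^9n)$ in total.
An end whose link does not enter $D$ at this moment is scanned with probability at most $\delta/Q$.
By $(*)$ again, such scans cost $O(M)$ in expectation.

\medskip\noindent\emph{The remaining work.}
We implement (a) by Lemma~\ref{lem:explicit}.
In expectation each level receives at most $M/P$ insertions, and a relabeling concerns at most one level.
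So all levels together cost $O(M+q(N+M/P)\log^3n)=O(M+N\log^4n)$.

When level $i$ cuts off $C$, we update the partitions $\B_j$ for $j>i$ in $O(q|C|)$ time.
We also scan the ends of $D$ with labels in $C$, and delete from each level $j>i$ the links of color $j$ that leave $C$.
By $(*)$ this costs $O(N\log^8n)$ in total.
A part of $\A_{i+1}$ that does not qualify in (b) cannot qualify until it splits.
So we test only the newly created parts, by comparing three sizes.
We visit the levels only if the batch splits $\A$ or deletes a link of color less than $q$.

Finally, we maintain $\A_q+D$ by Lemma~\ref{lem:explicit}, in $O(M+N\log^9n)$ time.
A link that enters $D$ lay inside one part of $\A_q=\B_q$ before the splits of the current batch.
Hence we may insert it before passing on these splits, as Definition~\ref{def:batch} requires.
\end{proof}

\section{$O(n(\log\log n)^3)$ time algorithm for heights}
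\label{sec:heights}

Let $L=3\lambda$, $K=\log^{15}n$ and $K'=\log^{17}n$.
For $0\le i<L$ define
\[
\Delta_i=2^{i+1},\qquad \rho_i=40\lambda L\Delta_i,\qquad \tau_i=\sigma_i+3\rho_i,\qquad \sigma_{i+1}=\tau_i+\Delta_i,
\]
where $\sigma_0=1$, and put $\tau_L=\sigma_L$.
Note that $\tau_i=O(2^i\lambda^2)$ and $2^L=\Theta(\log^3n)$.

For $0\le i<L$, let $T_i$ contain each vertex of $G$ independently with probability $1/K$.
For each $v\in T_i$ we create a new vertex, called a \emph{terminal}, and join it to $v$ by a \emph{pendant} edge of length $\sigma_i$.
Let $T$ be the set of terminals and $G^+$ the resulting graph.
W.h.p.\ $N=|T|\le 2nL/K$.

Every edge $e$ of $G$ has an integer \emph{length} $\ell(e)\ge0$, initially $1$.
A \emph{node} is a connected component of the subgraph of $G$ formed by all vertices and the edges of length $0$.
A \emph{port} of a node is a pair $(u,e)$, where $u$ belongs to the node and $e$ is an edge of $G^+$ of positive length incident to $u$.
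If no edge of $G$ leaves a node, then the node is a component of $G$.
We declare it \emph{closed}, discard its pendant edges, and from then on only keep track of how it splits.
All other nodes, and their vertices, are \emph{open}.

Each open node has a \emph{height} $h$ and a \emph{stage} in $\{0,\dots,L\}$.
Both are initially $0$, never decrease, and are shared by the vertices of the node.
If a deletion splits a node, the pieces inherit them.
Terminals have height $0$.
We keep three invariants.
\begin{enumerate}[({I}1)]
\item $|h(u)-h(v)|\le\ell(uv)$ for every edge $uv$ of $G^+$ outside the closed nodes.
\item A node of stage $i$ has height at most $\tau_i$. We call $\tau_i$ its \emph{cap}.
\item An edge of $G$ of positive length that is incident to a node of stage $i$ has length at least $2^i$.
\end{enumerate}
An edge $wu$ of positive length is \emph{tight into} the node of $u$ if $h(u)=h(w)+\ell(wu)$.
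We use two operations.

\paragraph{Lifting.}
If an open node is below its cap and has no tight edge into it, we increase its height by $1$.
This preserves the invariants.

\paragraph{Carving.}
Let $x$ be an open vertex of stage $i<L$ and height $\tau_i$.
Consider the subgraph of $G$ induced by the open vertices of stage at most $i$.
Let $B_r$ be the set of its vertices within distance $r$ of $x$, let $c_r$ be the number of its edges that leave $B_r$, and let $w_r=c_0+\dots+c_{r-1}$.
Take the smallest $r\le\rho_i$ with
\begin{equation}
\label{eq:sparse}
c_r\le w_r/(L\Delta_i),
\end{equation}
or $r=\rho_i$ if there is none.
The \emph{ball} $B=B_r$ is a union of nodes.
By (I1),
\begin{equation}
\label{eq:high}
h(v)\ge\tau_i-\rho_i=\sigma_i+2\rho_i\qquad\text{for all }v\in B.
\end{equation}
So all vertices of $B$ have stage exactly $i$, and none belongs to $T_0\cup\dots\cup T_i$.
For an offset $\theta\in\{0,\dots,\Delta_i-1\}$, a \emph{carving of stage $i$} does the following.
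\begin{itemize}
\item Every $v\in B$ moves to stage $i+1$. Its new height is the smallest integer that is strictly greater than $h(v)$ and congruent to $\theta$ modulo $\Delta_i$.
\item Every edge inside $B$ gets length equal to the difference of the new heights of its endpoints.
\item Every edge of $G$ leaving $B$ has its length increased by $\Delta_i$.
\end{itemize}
We use the smallest $\theta$ that minimizes the total new length inside $B$.
Averaged over $\theta$, the new height difference along an edge equals the old one.
So, by (I1), the total length of the edges inside $B$ does not increase.

Heights grow by at most $\Delta_i$ and end up at most $\sigma_{i+1}$.
Hence all three invariants are preserved, also on pendant edges.
Edges of length $0$ keep length $0$, and edges of positive length join distinct nodes.

\paragraph{The algorithm.}
In each round we delete the given edge, and then lift nodes as long as possible.
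A moment at which no lift is possible is \emph{stable}.
If some node of stage less than $L$ is now at its cap, we take the smallest such stage and the smallest vertex $x$ of this stage that is at its cap.
We carve around $x$, lift again, and repeat.

At the end of a round, an open node is called \emph{top} if its height is $\tau_L$, and \emph{ordinary} otherwise.
Every ordinary node has a tight edge into it.
Top nodes have stage $L$ and, by (I1), no pendant edges.

\medskip
We want to show that all balls are small, since they avoid the random set $T_i$.
The difficulty is that the lengths depend on the terminals.
The next lemma limits this dependence.

\begin{lemma}
\label{lem:independent}
Let $0\le i<L$.
In each round, the carvings of stages less than $i$ precede all other carvings.
Their rounds, balls and offsets depend only on $T_0,\dots,T_{i-1}$ and the sequence of deletions.
\end{lemma}

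\begin{proof}
Call a vertex \emph{low} if it is open and has height less than $\sigma_i$.
All open vertices of stage less than $i$ are low.
At a stable moment, start at a low vertex $v$ and follow tight edges backwards, moving freely inside nodes.
We pass only through low vertices, and arrive either at a terminal created for $T_0,\dots,T_{i-1}$ or at a node of stage less than $i$ that is at its cap.
The length of this \emph{supporting path}, plus the cap in the second case, equals $h(v)$.
By (I1) and (I2), this quantity bounds $h(v)$ from above for as long as the path and the cap remain unchanged.

By~\eqref{eq:high}, a carving of stage at least $i$ has no low vertex in its ball, so it leaves all supporting paths intact.
Neither it nor the lifts that follow it can change the height of a low vertex.
In particular, no node of stage less than $i$ reaches its cap before the next deletion.
This proves the first claim.

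Now compare two runs that agree on $T_0,\dots,T_{i-1}$.
Consider the first stable moment of each round, and the first stable moment after each carving of stage less than $i$.
We show by induction that at these moments the runs have made the same carvings of stages less than $i$, and have the same low vertices with the same heights.

Let $v$ be low in the first run.
The vertices of its supporting path have always been low in that run.
By induction they were low in the second run up to the latest deletion or carving, so no carving of stage at least $i$ has included them there.
Hence in the second run they are open, and the path has the same length and the same start.
So the height of $v$ in the second run is at most its height in the first.
By symmetry the heights are equal.
Whether a carving of stage less than $i$ comes next, and what it does, is determined by the low vertices and the edges between them.
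This completes the induction.
\end{proof}

Let $\ell_i(e)$ be the length that an edge $e$ of $G$ would currently have if only the changes made by carvings of stages less than $i$ had been applied.
It equals $\ell(e)$ as long as both endpoints have stage at most $i$.
Once an endpoint has stage at least $i$, the edge cannot lie inside a ball of a smaller stage, so $\ell_i(e)$ can only grow.

\begin{lemma}
\label{lem:small}
W.h.p., in every carving of every stage $i$ we have $|B_{\rho_i}|\le K'$, and the chosen radius satisfies~\eqref{eq:sparse}.
In particular, every node has at most $K'$ vertices.
\end{lemma}

\begin{proof}
Let $\Gamma_t$ be the graph $G$ at the end of round $t$, with lengths $\ell_i$.
By Lemma~\ref{lem:independent} it is independent of $T_i$.
A fixed set of more than $K'$ vertices avoids $T_i$ with probability at most $\exp(-\log^2n)$.
So w.h.p., for all $i$, $t$ and $x$, the ball of radius $\rho_i$ around $x$ in $\Gamma_t$ either meets $T_i$ or has at most $K'$ vertices.

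Consider a carving of stage $i$ around $x$ in round $t$.
By Lemma~\ref{lem:independent}, the lengths $\ell_i$ are already those of $\Gamma_t$, so $B_{\rho_i}$ is contained in the ball above.
It suffices to show that this ball avoids $T_i$.

Suppose that $\Gamma_t$ contains a path of length at most $\rho_i$ from some $a\in T_i$ to $x$.
Look at the moment just before the first carving of stage $i$ whose ball contains a vertex $v$ of this path.
It is no later than the current carving.
At that moment all vertices of the path are open and have stage at most $i$.
Let $u$ be the last vertex before $v$ on the path that has stage less than $i$, or $u=a$ if there is none.
In both cases $h(u)\le\sigma_i$.
Every edge between $u$ and $v$ has an endpoint of stage $i$, so its length is at most its later length in $\Gamma_t$.
By (I1) we get $h(v)\le\sigma_i+\rho_i$, which contradicts~\eqref{eq:high}.

Finally, suppose that~\eqref{eq:sparse} fails for all $r\le\rho_i$.
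Then $w_1\ge1$ and $w_{r+1}>(1+1/(L\Delta_i))w_r$, so $w_{\rho_i}\ge e^{19\lambda}>\log^{27}n$.
But $c_r\le3K'$ gives $w_{\rho_i}\le3K'\rho_i\le\log^{21}n$, a contradiction.
\end{proof}

From now on we assume that the conclusion of Lemma~\ref{lem:small} holds and that $N\le2nL/K$.
Let $\Lambda_i$ be the sum of the last values of $\ell_i(e)$ over all edges $e$ of the initial graph $G$.

\begin{lemma}
\label{lem:length}
For all $0\le i\le L$ we have $\Lambda_i=O(n)$.
Only $O(n/2^i)$ edges of $G$ ever have positive length while incident to a node of stage $i$.
\end{lemma}

\begin{proof}
Assign each edge to the first carving of stage $i$ whose ball contains one of its endpoints, if this happens while the edge exists.
At that moment its length is at most its contribution to $\Lambda_i$.
An edge $e$ is counted in $c_r$ for at most $\ell(e)$ values of $r$.
So the value $w_r$ of a carving is at most the total length of the edges assigned to it.
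Hence the values $w_r$ of all carvings of stage $i$ add up to at most $\Lambda_i$.

The edges inside a ball contribute to $\Lambda_{i+1}$ at most as much, in total, as they do to $\Lambda_i$.
The other edges assigned to a carving are exactly the $c_r$ edges in~\eqref{eq:sparse}.
Stage $i$ adds $\Delta_i$ to each of them at most twice, once for each endpoint.
Unassigned edges contribute equally to both sums.
Therefore
\[
\Lambda_{i+1}\le\Lambda_i+2\Delta_i\sum c_r\le\Lambda_i+\frac2L\sum w_r\le\Bigl(1+\frac2L\Bigr)\Lambda_i .
\]
As $\Lambda_0\le3n/2$, we get $\Lambda_i=O(n)$.

If an edge has positive length when one of its endpoints enters stage $i$, then $\ell_i(e)\ge2^i$ from that moment on.
There are at most $\Lambda_i/2^i$ such edges.
\end{proof}

\begin{lemma}
\label{lem:heights}
There are $O(n\lambda^3)$ pairs $(p,j)$ such that, at some moment, $p$ is a port of a node of height $j$.
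The nodes, their ports and their heights can be maintained explicitly in $O(n\lambda^3)$ total time.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:length} and (I2), each stage accounts for $O(n/2^i)\cdot(\tau_i+1)=O(n\lambda^2)$ pairs on edges of $G$.
Pendant edges account for $O(N\tau_L)=O(n)$ pairs.

Each vertex points to its node, and each node stores its ports and the number of tight edges into it.
A lift costs $O(1)$ per port, and an open node has at least one port.
So lifts cost $O(n\lambda^3)$ in total.
When a node of stage less than $L$ reaches its cap, we put its vertices into a van Emde Boas tree~\cite{vEB}, ordered by stage and then by name.
This happens once per vertex and stage, and costs $O(\lambda)$ per vertex.

A ball is found by Dijkstra's algorithm, increasing $r$ in unit steps.
Since $|B|\le K'$ and $r\le w_r$, this takes $O(|B|\lambda+w_r)$ time.
The new length of an edge inside $B$ with old heights $h_1\le h_2$ is $\Delta_i$ times the number of integers in $(h_1,h_2]$ congruent to $\theta$.
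So the best offset is found by counting residues, in time linear in the number and total length of these edges.
For each ball we build the structure of Lemma~\ref{lem:hlt} on its edges of length $0$, at a cost of $O(|B|\lambda^2)$ including all later deletions.
The balls of one stage are disjoint, so a stage costs $O(n\lambda^2+\Lambda_i)$.

When an edge of length $0$ is deleted, the structure of the last ball containing it tells us whether its node splits.
If so, we find the smaller piece by two interleaved searches, as in~\cite{ES,LS}, and move its vertices and ports to a new node.
A vertex is in the smaller piece at most $\log K'=O(\lambda)$ times per stage.
\end{proof}

\section{$O(n(\log\log n)^7)$ time algorithm}
\label{sec:main}

We now assign a terminal to each ordinary node, so that Lemma~\ref{lem:dense} can be applied.
All notions in this section refer to the ends of rounds.

Give the terminals distinct \emph{ranks} by a uniformly random permutation.
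The process of Section~\ref{sec:heights} does not depend on it.
A terminal is an \emph{ancestor} of an ordinary node if it has a path to the node that consists of edges of length $0$ and of tight edges traversed upwards.
Every ordinary node has an ancestor.
The \emph{label} of the node, and of its vertices, is its ancestor of smallest rank.
A terminal is its own label.

A \emph{port change} is a pair consisting of a port and a round in which the height or label of its vertex changes.

\begin{lemma}
\label{lem:labels}
The expected number of port changes is $O(n\lambda^7)$, and the labels can be maintained in $O(n\lambda^7)$ expected time.
W.h.p.\ no vertex has more than $O(\log n)$ labels while its height stays the same.
\end{lemma}

\begin{proof}
Suppose that an ordinary vertex $v$ has the same height after two consecutive rounds.
A carving strictly raises all heights in its ball, so $v$ was not carved in the second round.
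Its node is therefore contained in its previous node, and no edge incident to it has become shorter.
Let $wu$ be tight into this node after the second round.
Neither $h(w)$ nor $\ell(wu)$ has decreased, and (I1) held before the round.
So both are unchanged, and the edge was tight before.
By induction on height, every ancestor of $v$ was an ancestor before.

Thus, while $v$ keeps its height, its set of ancestors only shrinks.
Order these ancestors by decreasing time of departure.
Every label of $v$ has the smallest rank in some prefix of this order.
The $j$-th ancestor is such a prefix minimum with probability $1/j$, and these events are independent.
If there are initially $A$ ancestors, then $v$ has at most $1+\ln A$ labels in expectation, and $O(\log n)$ labels w.h.p.

To bound $A$, put $\tau_{-1}=0$.
A node with height in $(\tau_{i-1},\tau_i]$ has stage at least $i$.
By (I3), an upward path enters at most $\tau_i/2^i+1=O(\lambda^2)$ such nodes.
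So it visits $O(\lambda^3)$ nodes in all.
Each node has at most $(L+3)K'=2^{O(\lambda)}$ ports, and hence $\ln A=O(\lambda^4)$.
Together with Lemma~\ref{lem:heights}, this gives $O(n\lambda^7)$ port changes in expectation.

To maintain the labels, call a tight edge a \emph{witness} of its upper node if both endpoints have the same label.
Each node counts its witnesses.
When a node splits, we distribute them by scanning the smaller piece.
After the heights of a round are final, we mark as \emph{dirty} the nodes whose height has changed.
Then we repeatedly mark every ordinary node that has no witness left, apart from those coming from dirty nodes.

An unmarked node keeps its label.
By induction on height and the first paragraph, a dirty node of unchanged height gets a label of strictly larger rank.
We compute the labels of the dirty ordinary nodes by a memoized recursion along tight edges, and update the witnesses at their ports.
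All this costs $O(1)$ per port change.
\end{proof}

\begin{definition}
The \emph{layer} of an ordinary vertex is the pair $(h,s)$, where $h$ is its height and $s$ is the number of times its label has changed since it reached this height.
We order the pairs lexicographically and identify them with $1,\dots,H$, where $H=O(\tau_L\log n)=O(\log^5n)$.
Terminals have layer $0$.
Top and closed vertices have layer $\infty$.
\end{definition}

Layers never decrease, and a label changes only together with the layer.
The vertices of a node have been in one node since their last carving, which raised all their heights.
So they have the same layer, and they entered it in the same round.

Let $G_k$ be the subgraph of $G^+$ induced by the layers $0,\dots,k$.
This graph only shrinks.
Let $\A_k$ be the partition of $T$ by the components of $G_k$.
Let $X_k$ be the set of edges of positive length for which the larger of the layers of the two endpoints is $k$.
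We regard these edges as links, labeled by the labels of their endpoints.

\begin{lemma}
\label{lem:layers}
For $1\le k\le H$ we have $\A_k=\A_{k-1}+X_k$.
The changes of $\A_{k-1}$ and $X_k$ in one round form a batch in the sense of Definition~\ref{def:batch}.
\end{lemma}

\begin{proof}
An ordinary vertex is joined to its label by a path that runs through its own node and through strictly smaller layers.
So every vertex of $G_k$ is connected to its label in $G_k$, and likewise for $G_{k-1}$.
An edge of $G_k$ that is not in $G_{k-1}$ either belongs to $X_k$, or lies inside a node and has equal labels.
This proves the equality.

In round $0$ every partition starts as $\{T\}$, so any insertion is allowed.
Consider a later round, and let $G'$ be the graph $G_{k-1}$ before it.
We claim that if a vertex $u$ of $G'$ has layer at most $k$ after the round, then both its old and its new label are connected to $u$ in $G'$.
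For the old label we have just seen this.
The path to the new label uses smaller layers, which are contained in $G'$, and vertices of the new node of $u$.
These either still have layer less than $k$, or entered layer $k$ in this round together with $u$.
So they also belong to $G'$, and the claim follows.

Suppose that an end of a link that stays in $X_k$ changes its label.
Then its vertex has changed its layer, so it belongs to $G'$.
By the claim, the relabeling stays inside an old part of $\A_{k-1}$.
Next, an edge that enters $X_k$ is an edge of $G'$.
By the claim, its two new labels lie in one old part of $\A_{k-1}$.
Hence we may perform the insertions and relabelings first, then the deletions, and then the splits.
\end{proof}

\begin{theorem}
\label{thm:main}
There is a Monte Carlo algorithm that, given an undirected graph with $n$ vertices and $m\ge n/2$ edges, processes any sequence of edge deletions in $O(m(\log\log n)^7)$ expected total time and answers connectivity queries in $O(1)$ worst-case time.
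With high probability all its answers are correct.
\end{theorem}

\begin{proof}
By the reduction in Section~\ref{sec:prelim}, it suffices to obtain $O(n\lambda^7)$ time for the graph $G$ of maximum degree $3$.
We maintain the nodes, heights and labels by Lemmas~\ref{lem:heights} and~\ref{lem:labels}.

\medskip\noindent\emph{Ordinary nodes.}
The partition $\A_0$ is split into singletons in round $0$.
For $k=1,\dots,H$ we maintain $\A_k=\A_{k-1}+X_k$ by a separate instance of Lemma~\ref{lem:dense}, with fresh random bits.
By Lemma~\ref{lem:layers} its input is valid.
The input depends only on the deletions, the terminals, the ranks and the earlier instances.

In each round we run, in increasing order of $k$, only the instances with a nonempty batch.
The priority queue needed for this has a polylogarithmic universe.
A trie of constant depth, with a bit mask in each vertex, implements it in $O(1)$ time per operation.
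Every insertion or relabeling of a link is caused by a port change at one of its ends.
So the expected total time of all instances is
\[
O\bigl(n\lambda^7+HN\log^9n\bigr)=O\bigl(n\lambda^7+nL\log^{14}n/K\bigr)=O(n\lambda^7).
\]

\noindent\emph{Top nodes.}
Let $F$ be the multigraph with one vertex for each part of $\A_H$ and one for each top node.
An ordinary vertex of $G$ is represented by the part containing its label, and a top vertex by its node.
Each edge of $G$ that leaves a top node gives an edge of $F$ between the representatives of its endpoints.
Two open vertices are connected in $G$ if and only if their representatives are connected in $F$.

We build $F$ in round $0$ and keep it in the structure of Lemma~\ref{lem:hlt}.
If a vertex stays ordinary in a round, then its old and new labels lie in one old part of $\A_H$.
So, as in Lemma~\ref{lem:explicit}, a label change only moves an end between two lists.
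A vertex of $F$ is created when a part of $\A_H$ splits, when a top node splits into two open pieces, or when a node becomes top.
We join it by a temporary edge to the previous representative of one of its elements.
Then we insert the new edges and reattach ends, in the case of a split those on the smaller side.
Obsolete and temporary edges are deleted last.
Every inserted edge stays within one component of the graph before the round.
Thus the components of $F$ gain single vertices and split, but never merge.

By Lemma~\ref{lem:length}, only $O(n/\log^3n)$ edges ever leave top nodes.
Consequently $O(N+n/\log^3n)$ vertices of $F$ are created.
An end is reattached at most $\log N$ times because of splits of $\A_H$, once when its node becomes top, and at most $\log K'$ times afterwards.
So $F$ undergoes $O(n/\log^2n)$ updates, which take $O(n)$ time.

We store a component identifier with each vertex of $F$.
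When a component splits, the piece with fewer vertices gets a new identifier.
The potential $\sum_C|C|\log|C|$, summed over the components of $F$, shows that there are $O(\log n)$ such changes per created vertex.
They take $O(n)$ time in total.

\medskip\noindent\emph{Queries.}
The component of a closed vertex is its node.
For an open vertex we follow a constant number of pointers to its representative in $F$ and read the identifier stored there.
A query compares the results for its two vertices.
The answers are correct unless one of the failures in Section~\ref{sec:heights}, in Lemma~\ref{lem:labels}, or in the $H$ instances of Lemma~\ref{lem:dense} occurs.
\end{proof}

As observed in~\cite{AKLPRT}, correct answers are determined by the graph and reveal nothing about the random bits.
So the theorem also holds when the deletions depend on the answers to earlier queries.

\section{Conclusion and open problems}

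Decremental connectivity in general graphs can be solved in amortized time polynomial in $\log\log n$.
This confirms the conjecture of~\cite{LS}, and it shows that the lower bound of~\cite{PD} has no decremental counterpart, even for sparse graphs.

The question of Holm and Rotenberg~\cite{HR} whether $O(m)$ total time is possible remains open.
In planar graphs the last factors are removed by tabulating tiny regions.
Our reduction produces no such regions, so linear time seems to need another idea.
We would also like to know whether $o(m\log n)$ time can be achieved by a Las Vegas or deterministic algorithm.
In our algorithm the obstacle to Las Vegas correctness is the use of fingerprints in Lemma~\ref{lem:dense}.

\end{document}
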